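\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[parfill]{parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\mf}{\mathfrak}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\tle}{\trianglelefteq}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\INC}{\mathrm{INC}}
\newcommand{\PS}{\mathrm{PSPACE}}

\title[The primitive spectrum for $\mf q(n)$]{The primitive spectrum for the queer Lie superalgebra and polynomial space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Primitive spectrum, queer Lie superalgebra, completion functors, Shapovalov determinant, Kazhdan--Lusztig order, polynomial space}

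\begin{document}

\begin{abstract}
We prove that deciding inclusions between primitive ideals for the queer Lie superalgebra $\mf q(n)$ is PSPACE-complete under nondeterministic polynomial time reductions. Hence, unless the counting hierarchy equals PSPACE, the primitive spectrum cannot be described by Kazhdan--Lusztig polynomials, or by any other signed counting formula, as it can for reductive Lie algebras.

The proof has two parts. We embed the left preorder relative to any parabolic subgroup into the inclusion order in larger rank. We then show that deformed Shapovalov maps for $\mf q(n)$ simulate arbitrary Boolean circuits.
\end{abstract}
\maketitle

\section{Introduction}

We study the inclusion order on the primitive ideals for the queer Lie superalgebra $\mf q(n)$. The queer and periplectic Lie superalgebras form the two series of classical Lie superalgebras which are not basic.

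For a reductive Lie algebra, the inclusion order is the left Kazhdan--Lusztig order, see \cite{Vo}. Musson \cite{Mu} showed that the primitive ideals of a simple classical Lie superalgebra are still annihilators of simple highest weight modules. For $\mf{gl}(m|n)$, a Kazhdan--Lusztig description of their inclusions was proposed by Coulembier and Musson \cite{CMu} and proved by Coulembier \cite{Co}. Chen and Coulembier \cite{CC} then described the inclusions for all classical Lie superalgebras in terms of composition factors of completion functors. What remains is to turn that description into combinatorics.

For $\mf q(n)$, families of inclusions were found by Coulembier and Mazorchuk \cite{CMa}. Brundan and Davidson \cite{BD} expressed the characters for half-integer weights in terms of Webster's orthodox basis, and examples of Tsuchioka, recorded there, show that this can differ from Lusztig's canonical basis. That excludes one candidate for the characters. It excludes no other, and does not decide the matter for the primitive spectrum, which only sees whether certain multiplicities vanish.

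We show that the obstruction is not a matter of finding the right basis. Let $\INC$ be the problem of deciding whether $J_\la\subseteq J_\mu$, where $J_\la$ is the annihilator of the simple $\mf q(n)$-module with highest weight $\la\in(\frac12+\Z)^n$. Our main result, Theorem~\ref{main}, states that
$$\INC\in\PS\qquad\text{and}\qquad \mathrm{NP}^{\INC}=\PS,$$
and that two queries to $\INC$ suffice. Kazhdan--Lusztig polynomials, on the other hand, are signed counts of efficiently recognisable objects. So if the primitive spectra of the algebras $\mf q(n)$ could be read off from them in polynomial time, or even with a bounded number of nested exponential sums, then PSPACE would collapse to a finite level of the counting hierarchy.

The first difficulty is that an inclusion may arise from any sequence of completion functors, so that it is hard to prove that an inclusion does not hold. We resolve this by adding large entries to the highest weights, in such a way that only the functors from a prescribed parabolic subgroup can contribute. Adding entries to control Kazhdan--Lusztig data is a familiar idea for symmetric groups, see \cite{WY,LM}.

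The second difficulty is to compute any multiplicities at all. We identify some of them with ranks of explicit operators on coinvariant algebras, using Soergel's equivalence \cite{So} and Gorelik's Shapovalov determinant \cite{Go}. This determinant has factors $y_i+y_j$ as well as $y_i-y_j$. The resulting signs create enough cancellation to simulate a circuit. The idea of programming a contravariant form goes back to Williamson \cite{Wi}. The ranks we obtain are dimensions of spaces of partial derivatives, whose complexity was studied in \cite{GKPT}.

We do not know whether $\INC$ is PSPACE-hard under deterministic reductions. We also do not settle the corresponding question for $\mf{pe}(n)$.

The paper is organised as follows. Section~\ref{SecPrel} fixes notation and collects known results. In Section~\ref{SecPar} we relate parabolic subgroups to the primitive spectrum. In Section~\ref{SecSh} we prove the rank formula, and in Section~\ref{SecNet} we construct the weights to which we apply it. Section~\ref{SecMain} contains the main theorem.

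\section{Preliminaries}\label{SecPrel}

We work over $\C$ and do not distinguish between a module and its parity shift.

\subsection{Category $\cO$}
Let $\mf g=\mf q(n)$, with even part $\mf{gl}(n)$, standard Cartan subalgebra $\mf h$ and standard Borel subalgebra, see \cite{CW}. We write $W=S_n$ and $\alpha_{ij}=\varepsilon_i-\varepsilon_j$. Let $\rho$ be half the sum of the positive even roots, and let $\le$ be the usual order on weights.

Put $\Lambda_n=(\frac12+\Z)^n$ and $|\la|=\max_i|\la_i|$. For $\la\in\Lambda_n$, the algebra $U(\mf h)$ acts in weight $\la$ through a non-degenerate Clifford algebra, whose simple module has dimension $d_n=2^{\lceil n/2\rceil}$. Let $M_\la$ be the Verma module induced from it, $L_\la$ its simple quotient and $J_\la$ the annihilator of $L_\la$. Two weights have the same central character if and only if their multisets of entries agree after cancelling pairs $\{b,-b\}$. A weight without such a pair is \emph{typical}.

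Let $K_n$ be the Grothendieck group of the category $\cO$ with weights in $\Lambda_n$. We denote a module and its class by the same letter. A class is \emph{effective} if it is a non-negative combination of simple modules. Its \emph{constituents} are the simple modules with non-zero coefficient.

Let $M^0_\eta$ and $L^0_\eta$ be the Verma and simple $\mf{gl}(n)$-modules with highest weight $\eta-\rho$. If the restriction of $X\in K_n$ is $\sum c_\eta M^0_\eta$, we set $\chi(X)=\sum c_\eta e^\eta$. This finite sum determines $X$, and
\begin{equation}\label{chi}
\chi(M_\la)=d_n\,e^\la\prod_{i<j}(e^{\alpha_{ij}/2}+e^{-\alpha_{ij}/2}).
\end{equation}
If $L_\mu$ is a constituent of $M_\la$, then $\mu+\rho$ is a permutation of an exponent in \eqref{chi}. So, after sorting, corresponding entries of $\mu$ and $\la$ differ by less than $n$.

An \emph{inversion} of $\la$ is a pair $i<j$ with $\la_i>\la_j$. For $v\in\Z$, set $r_\la(p,v)=\#\{i\le p\mid\la_i>v\}$. We write $\mu\preceq\la$ if $\mu\in W\la$ and $r_\mu\le r_\la$. This is the Bruhat order. It is generated by the relations $s_{ij}\la\prec\la$ for inversions, and $\mu\preceq\la$ if and only if $[M^0_\la:L^0_\mu]\neq0$.

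\subsection{Completion functors}
Let $s=s_{i,i+1}$. A module is \emph{$s$-finite} if the corresponding copy of $\mf{sl}(2)$ acts locally finitely. By the classification of finite dimensional simple $\mf q(2)$-modules, $L_\la$ is $s$-finite if and only if $\la_i>\la_{i+1}$. Otherwise we call it \emph{$s$-free}.

\begin{lem}\label{Wact}
Permuting the exponents in $\chi$ defines an action of $W$ on $K_n$, with $wM_\la=M_{w\la}$. If $L_\la$ is $s$-finite, then $sL_\la=-L_\la$. Otherwise $(s-1)L_\la$ is effective and has only $s$-finite constituents.
\end{lem}
\begin{proof}
The completion functor $G_s$ of \cite[\S4.2]{CC} commutes with restriction to $\mf{gl}(n)$. There it is dual to the twisting functor, see \cite{AS,KM}. So it kills $s$-finite modules, the natural map $N\to G_sN$ has $s$-finite kernel, and $\chi(G_sN)=s\chi(N)$ if $N$ has no non-zero $s$-finite quotient.

Induction and coinduction preserve $s$-finiteness, so the restriction of an $s$-free simple module $L$ has no non-zero $s$-finite quotient. Hence $sL$ is the class of $G_sL$, which contains $L$. For $s$-finite $L$, the polynomial $\chi(L)$ is antisymmetric. Finally, $1+s$ kills the effective class $(s-1)L$ and sends each $s$-free simple module to a non-zero effective class. So $(s-1)L$ has no $s$-free constituent.
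\end{proof}

In particular, $1+s$ preserves effectivity, and the function $[-:L_\mu]$ is $s$-invariant if $L_\mu$ is $s$-free.

For a standard parabolic subgroup $W'\subset W$, we set $\Sigma_{W'}=\sum_{w\in W'}w$ and write
$$\la\tle_{W'}\mu\quad\text{if}\quad[wL_\la:L_\mu]\ne0\ \text{ for some }w\in W'.$$
Products of the effective operators $1+s$, with $s\in W'$, span $\Z W'$. So $\tle_{W'}$ is the preorder generated by the relations $[sL_\la:L_\mu]\neq0$, for simple $s\in W'$.

By \cite[Theorem 4.3]{CC}, we have $J_\la\subseteq J_\mu$ if and only if $L_\mu$ is a subquotient of some $G_{s_1}\cdots G_{s_k}L_\la$. As the $G_s$ are left exact, this says that
\begin{equation}\label{incl}
J_\la\subseteq J_\mu\quad\Longleftrightarrow\quad\la\tle_W\mu .
\end{equation}

\subsection{The Shapovalov determinant}
Let $R=\C[[y_1,\dots,y_n]]$. Since no entry of $\la$ is zero, the simple Clifford module deforms flatly to the weight $\la+y$. Let $\varphi_\la$ be the canonical map from the module induced from this deformation to the coinduced one. Its specialisation at $y=0$ has image $L_\la$.

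Call a local homomorphism $\gamma:R\to\C[[t]]$ an \emph{arc} if it kills no $y_i\pm y_j$ with $i<j$, and write $v_\gamma$ for the resulting valuation. Gorelik's determinant formula \cite[\S11]{Go} says that the cokernel of $\varphi_\la\otimes_R\C[[t]]$ has character
\begin{equation}\label{sum}
\sum_{\substack{i<j\\ \la_i>\la_j}}v_\gamma(y_i-y_j)\ch M_{s_{ij}\la}+\sum_{\substack{i<j\\ \la_i+\la_j=0}}v_\gamma(y_i+y_j)\frac{\ch M_{\la-\alpha_{ij}}}{1+e^{-\alpha_{ij}}}.
\end{equation}
The constituents of this cokernel are among those of $M_\la$. We can let one valuation in \eqref{sum} grow while the others stay fixed. Therefore each term is the character of an effective class whose constituents occur in $M_\la$. This gives the following.

\begin{lem}\label{link}
If $\mu\preceq\la$, every constituent of $M_\mu$ occurs in $M_\la$. If $i<j$ and $\la_i+\la_j=0$, then $L_{\la-\alpha_{ij}}$ occurs in $M_\la$. If $\la$ is typical and has no inversions, then $M_\la$ is simple.
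\end{lem}

\subsection{Translation functors}
For a positive half-integer $b$, we have operators on $K_n\otimes\mathbb Q$ with
$$\mathsf F_bM_\la=\sum_{\la_i\in\{b,-b-1\}}M_{\la+\varepsilon_i},\qquad \mathsf E_bM_\la=\sum_{\la_i\in\{b+1,-b\}}M_{\la-\varepsilon_i}.$$
Up to a factor $2$, they come from tensoring with the natural module or its dual and projecting to a central character, see \cite{BD}. So they preserve effectivity. The divided power $\mathsf F_b^{(r)}=\mathsf F_b^r/r!$ raises $r$ distinct entries in all possible ways.

\subsection{Complexity}
Weights are written in unary. The class GapP consists of the differences of two $\#\mathrm P$ functions, that is, the signed counts of objects of polynomial size which can be recognised in polynomial time. The counting hierarchy $\mathrm{CH}\subseteq\PS$ is the union of the classes $\mathrm{PP},\mathrm{PP}^{\mathrm{PP}},\dots$. It is unchanged by GapP oracles, and $\mathrm{NP}^{\mathrm{CH}}=\mathrm{CH}$.

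\section{Parabolic subgroups and the primitive spectrum}\label{SecPar}

\begin{thm}\label{rigid}
Given $\la,\mu\in\Lambda_n$ and a standard parabolic subgroup $W'\subset S_n$, one can compute in polynomial time an integer $N\le n^2$ and weights $\la^c,\mu^r\in\Lambda_N$ such that
$$\la\tle_{W'}\mu\quad\Longleftrightarrow\quad J_{\la^c}\subseteq J_{\mu^r}.$$
\end{thm}

We first study the insertion of one large entry. Let $\nu\in\Lambda_n$ and let $A>|\nu|+5n$ be a half-integer. Write $\nu^{(p)}\in\Lambda_{n+1}$ for $\nu$ with $A$ inserted in position $p$.

Let $K(\nu)\subset K_{n+1}$ be spanned by the constituents of the modules $M_{w\nu^{(1)}}$, for $w\in S_{n+1}$. It is stable under $S_{n+1}$, since $1+s$ preserves effectivity. By \eqref{chi} and the description of central characters, these constituents have the form $L_{\kappa^{(p)}}$ with $|\kappa|\le|\nu|+n$.

For $X\in K(\nu)$, every exponent of $\chi(X)$ has exactly one coordinate which is at least $A-n/2$. We say that $X$ has \emph{depth} at least $p$ if this coordinate is always in a position $\ge p$. Going down in the Bruhat order moves the largest coordinate to the right, so $L_{\kappa^{(p)}}$ has depth at least $p$. By considering highest weights, we see that $X$ has depth at least $p$ if and only if it is a combination of modules $L_{\kappa^{(q)}}$ with $q\ge p$.

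Let $\pi_pX$ be the coefficient of $e^{(A+n/2)\varepsilon_p}$ in $\chi(X)$, regarded as a polynomial in the other $n$ variables and multiplied by $(d_n/d_{n+1})e^{(1/2,\dots,1/2)}$. This normalisation gives $\pi_pM_{\nu^{(p)}}=\chi(M_\nu)$.

\begin{lem}\label{flat}
We have $\pi_pL_{\nu^{(p)}}=\chi(L_\nu)$ for all $p$.
\end{lem}
\begin{proof}
The map $\pi_1$ computes the eigenspace in which the first coordinate equals $A$. In $L_{\kappa^{(1)}}$ this is a simple module for $\mf q(1)\oplus\mf q(n)$. Hence $\pi_1L_{\kappa^{(1)}}=\chi(L_\kappa)$.

For $p=n+1$, consider the module parabolically induced from the simple $\mf q(n)\oplus\mf q(1)$-module with highest weight $\nu^{(n+1)}$. It is a quotient of $M_{\nu^{(n+1)}}$, so the highest weights of all its constituents end in $A$. The eigenspace in which the last coordinate equals $A$ is the simple inducing module. So the induced module is simple, and its character gives the claim for $p=n+1$.

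Now let $s=s_{p,p+1}$ and $L=L_{\kappa^{(p+1)}}\in K(\nu)$. This module is $s$-free, so $sL$ is effective. It has depth at least $p$, and therefore
$$\pi_{p+1}L=\pi_p(sL)=\sum_{\kappa'}[sL:L_{\kappa'^{(p)}}]\,\pi_pL_{\kappa'^{(p)}}.$$
By induction on $p$, every $\pi_pL_{\kappa^{(p)}}$ is $\chi$ of an effective class. By Lemma~\ref{link}, the highest weight space of $L$ generates a Verma module for the copy of $\mf q(2)$ belonging to $s$. Hence $sL$ has highest weight $\kappa^{(p)}$, and the term $\kappa'=\kappa$ occurs in the sum.

So the classes $\pi_pL_{\nu^{(p)}}$ increase with $p$, with effective differences. The first and the last equal $\chi(L_\nu)$, and so do all the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
The subgroup $W'$ divides $\{1,\dots,n\}$ into consecutive blocks. Let $b(i)$ be the number of the block containing $i$. Put $D=\{(i,j)\mid b(i)<b(j)\}$ and $N=n+|D|$. Choose positive half-integers $A_{ij}$, for $(i,j)\in D$, which decrease with $i$ and increase with $j$. We require that they differ from one another, and exceed $|\la|+|\mu|$, by more than $10N$.

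The $j$th \emph{column} consists of the $A_{ij}$ in order of increasing $i$, followed by $\la_j$. The $i$th \emph{row} consists of $\mu_i$, followed by the $A_{ij}$ in order of increasing $j$. Let $\la^c$ be the concatenation of the columns, and $\mu^r$ that of the rows.

By \eqref{incl}, we must decide whether $[\sigma L_{\la^c}:L_{\mu^r}]\ne0$ for some $\sigma\in S_N$. Columns decrease and rows increase. By Lemma~\ref{Wact}, $L_{\la^c}$ is antisymmetric under permutations within columns, and $[-:L_{\mu^r}]$ is symmetric under permutations within rows. So the multiplicity vanishes unless $\sigma$ sends at most one position of each column to each row.

Such a $\sigma$ defines a matrix of zeros and ones whose row and column sums are the lengths of the rows and columns. Let $I$ be a union of initial blocks. The sum of the rows in $I$ exceeds the sum of the columns in $I$ by $|I||I^c|$. This forces ones on $I\times I^c$ and zeros on $I^c\times I$. The matrix therefore consists of ones on $D$ and the permutation matrix of some $w\in W'$.

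Up to the sign of the multiplicity, we can thus assume that $\sigma=\sigma_w$. Here $\sigma_w$ sends the position of $A_{ij}$ in $\la^c$ to its position in $\mu^r$, and the position of $\la_j$ to that of $\mu_{w(j)}$. It remains to prove that
\begin{equation}\label{reduce}
[\sigma_wL_{\la^c}:L_{\mu^r}]=[wL_\la:L_\mu].
\end{equation}

We delete the $A_{ij}$ from both words, largest first. Suppose that $A_{ij}$ is the largest remaining one, in position $p$ of the row word. Every remaining position after it in the column word is sent to a row below the $i$th. For an entry $A_{i'j'}$, this holds because those with $i'\le i$ and $j'\ge j$ have been deleted. For an entry $\la_{j'}$, it holds because $b(w(j'))=b(j')\ge b(j)>b(i)$.

So the current class $X=\sigma_wL_{\la^c}$ has depth at least $p$. By Lemma~\ref{flat}, the coefficient of $L_{\mu^r}$ in $X$ equals the coefficient, in $\pi_pX$, of the simple module for the shortened row word. By the same lemma, $\pi_pX$ is the induced permutation applied to the simple module for the shortened column word. Repeating this proves \eqref{reduce}.
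\end{proof}

\section{Deformed Shapovalov maps}\label{SecSh}

For a standard parabolic subgroup $W'$, let $H_{W'}$ be the quotient of $R$ by the ideal generated by the $W'$-invariants without constant term.

\begin{thm}\label{rank}
Let $n$ be even and let $L_\zeta$ be a constituent of $M_\la$. Let $\Phi:K_n\to\mathbb Q$ be additive, non-negative on simple modules and zero on all but finitely many of them. Assume that $\Phi(M_\la)=\Phi(L_\zeta)=1$, and set
$$\Delta=\prod_{\substack{i<j\\ \la_i>\la_j}}(y_i-y_j)^{\Phi(M_{s_{ij}\la})}\prod_{\substack{i<j\\ \la_i+\la_j=0}}(y_i+y_j)^{k_{ij}},$$
where $k_{ij}=\sum_{r\ge1}(-1)^{r-1}\Phi(M_{\la-r\alpha_{ij}})$. For every standard parabolic subgroup $W'$ which fixes $\la$, we have
$$[\Sigma_{W'}L_\la:L_\zeta]=\dim\Delta H_{W'}.$$
\end{thm}
\begin{proof}
Write $H=H_{W'}$. We allow the even Cartan subalgebra to act locally finitely on modules. The nilpotent part of its action then gives an action of $R$ by endomorphisms. We first realise $\Sigma_{W'}$ by an exact functor, then apply that functor to $L_\la$, and finally compute the multiplicity.

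\emph{An exact functor.} Let $\mf l=\bigoplus\mf q(m_k)$ be the Levi subalgebra for $W'$, and let $\mf k=\bigoplus\mf{sl}(m_k)$. Let $M$ be the Verma module for $\mf k$ with highest weight $-\rho_{\mf k}$. It is simple and projective. Let $M^H$ be its deformation over $H$, which has the same central character. For $N$ a direct sum of modules in the integral part of $\cO(\mf k)$, we set
$$\theta N=\mathcal L(M,N)\otimes_{U(\mf k)}M^H,$$
where $\mathcal L$ denotes the linear maps on which $\mf k$ acts locally finitely.

Soergel's theorem \cite{So} states that tensoring with the universal deformation of a regular dominant Verma module is an equivalence, from Harish-Chandra bimodules with the corresponding generalised right central character to the category $\cO$ with locally finite Cartan action. The universal deformation of $M$ is obtained from a regular one by translation to the walls. Since $M$ is projective, it follows that $\theta$ is exact.

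The functor $\theta$ commutes with tensoring by a finite dimensional module $E$. As $\mathcal L(M,M)=U(\mf k)/\mathrm{Ann}\,M$, we get $\theta(E\otimes M)=E\otimes M^H$, see \cite{Ja}.

On the Grothendieck group, $\theta$ acts as $\Sigma_{W'}$. Indeed, both kill the simple modules which are not antidominant. Both multiply by $|W'|$ the projective cover of an antidominant simple module. That cover is a translate of $M$, and has no other antidominant constituent.

\emph{The module $\theta L_\la$.} This is naturally a $\mf g$-module, with class $\Sigma_{W'}L_\la$. Write $\mf g=\mf u^-\oplus\mf l\oplus\mf u^+$ and $L_\la=L^{\rm top}\oplus L'$, where $L^{\rm top}$ is the $\mf l$-module generated by the highest weight space. The action map $\mf u^-\otimes L_\la\to L'$ is surjective, and the action map $L'\to(\mf u^+)^*\otimes L_\la$ is injective. The functor $\theta$ preserves these properties. So $\theta L^{\rm top}$ generates $\theta L_\la$ and meets each of its non-zero submodules.

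The weight $\la$ is constant on the blocks, so it is the only weight for $\mf l$ with its central character. Hence $L^{\rm top}$ is a simple projective Verma module for $\mf l$. It contains a simple Verma module for $\mf l_{\bar0}$, and this is a quotient of some $E\otimes M$. So $L^{\rm top}$ is a quotient, hence a direct summand, of $U(\mf l)\otimes_{U(\mf l_{\bar0})}(E\otimes M)$. Consequently $\theta L^{\rm top}$ is free over $H$.

The class of $\theta L^{\rm top}$ is $|W'|$ times that of $L^{\rm top}$. Its generalised $\la$-weight space is thus free of rank $d_n$ over $H$, so it is the deformed Clifford module. This space generates $\theta L_\la$ and meets every non-zero submodule. Therefore $\theta L_\la$ is the image of $\varphi_\la\otimes_RH$.

\emph{The multiplicity.} The assumptions imply that $[M_\la:L_\zeta]=1$, and that $\Phi=[-:L_\zeta]$ on the span of the constituents of $M_\la$. Among the modules killed by a fixed power of the maximal ideal of $R$, the module $L_\zeta$ has a projective cover, obtained from $\mf{gl}(n)$ by induction. Homomorphisms from it give an exact $R$-linear functor whose dimension is $[-:L_\zeta]$.

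In the limit over these powers, the source and target of $\varphi_\la$ become free $R$-modules of rank one. So $\varphi_\la$ becomes multiplication by some $\Delta'\in R$, and $[\theta L_\la:L_\zeta]=\dim\Delta'H$. Applying $\Phi$ to \eqref{sum} shows that $v_\gamma(\Delta')=v_\gamma(\Delta)$ for every arc $\gamma$. Arcs approximating a general curve in any given prime divisor show that $\Delta'$ and $\Delta$ have the same divisor. Hence they differ by a unit.
\end{proof}

\section{Networks}\label{SecNet}

A \emph{network} $\Gamma$ is a finite directed multigraph, with a total order on the vertices in which all arrows go forward, and with the following data.
\begin{enumerate}[(a)]
\item Each vertex $v$ has a \emph{size} $m_v\ge1$, written in unary. The head of any arrow has size at least $2$.
\item There are three distinguished vertices $o^+<o'<o$. The vertices $o^+$ and $o$ have the same size $m$ and no outgoing arrows. Exactly one arrow enters $o$, and it comes from $o'$.
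\end{enumerate}
With $h_r(X,Y)=\sum_{i=0}^{r-1}X^{r-1-i}Y^i$, we define
$$T=\bigotimes_v\C[c_v]/(c_v^{m_v}),\qquad \Delta_\Gamma=h_m(c_{o^+},-c_o)\prod_{v\to w}h_{m_w}(c_v,c_w).$$

\begin{thm}\label{net}
Given a network and a vertex $q$ of size $2$, one can compute in polynomial time weights $\la,\zeta\in\Lambda_n$, a standard parabolic subgroup $W'$, and a simple reflection $s$ which fixes $\la$ and commutes with $W'$, such that for some integer $C>0$
\begin{align*}
[\Sigma_{W'}(1+s)L_\la:L_\zeta]&=C\dim\Delta_\Gamma T,\\
[\Sigma_{W'}L_\la:L_\zeta]&=C\dim\Delta_\Gamma(T/c_qT).
\end{align*}
\end{thm}

The factors $h_r$ impose relations between the variables, in the following sense.

\begin{lem}\label{elim}
Let $b_1,\dots,b_\ell$ be elements of a commutative algebra $B$, with $b_i^{r_i}=0$. Put $r=\sum r_i$, $h=\prod h_{r_i}(X,b_i)$ and $P=\prod(X-b_i)$. Let $N$ be a commutative $B[X]$-algebra which is free as a module. For $0\le\kappa<r$, we have an isomorphism of $N$-modules
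$$h\,(N/X^{r-\kappa}N)\;\cong\;X^\kappa\,(N/PN).$$
\end{lem}
\begin{proof}
We have $hP=X^r$, with both factors monic. So multiplication by $X^\kappa$ on the left side, and by $h$ on the right side, identifies both with $X^\kappa h\,(N/X^rN)$.
\end{proof}

\subsection{The weight $\la$}
We subdivide each arrow $v\to w$ by a new vertex of size $m_w$, called a \emph{relay}. If necessary, we add an isolated vertex of size $1$, so that the total size $n$ is even. Each vertex $u$, old or new, receives $m_u$ consecutive positions and one \emph{value}. The entry of $\la$ in those positions is that value.

The \emph{column group} of an old vertex $v$ consists of $v$, followed by the relays of its outgoing arrows. These groups are placed from left to right in the given order. The \emph{level group} of an old vertex $w$ consists of $w$ and, with higher values, the relays of its incoming arrows. These groups occupy disjoint intervals of values, from top to bottom in the given order. Within each group of either kind, we let the values of the relays increase from left to right. The two requirements are compatible: they only ask for a common ordering of parallel arrows.

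The level groups up to that of $o^+$ get positive values, and the others negative values. The vertices $o^+$ and $o$ get values $a$ and $-a$. Apart from this pair, the absolute values differ from one another and from zero by at least $20n$. All values can be chosen of polynomial size. Let $i_0$ and $j_0$ be the last positions of $o^+$ and $o$.

We obtain a typical weight $\la'$ from $\la$ by replacing the entries of $o^+$ and of $o$ by
$$(a+2,\dots,a+2,a)\qquad\text{and}\qquad(-a+1,\dots,-a+1,-a-1).$$

For each arrow $u\to u'$ of the subdivided network, consider the pairs $(i,j)$ where $i$ is the last position of $u$ and $j$ is a position of $u'$ other than the last. Let $\cA$ be the set of all these pairs. They are inversions of $\la'$, and no position occurs both as a first and as a second member.

The \emph{rectangle} of an inversion $(i,j)$ of $\la'$ is the set of \emph{cells} $(p,v)\in\Z^2$ with $i\le p<j$ and $\la'_j<v<\la'_i$. Exchanging the two entries lowers $r_{\la'}$ by one exactly on this rectangle. Let $\cU$ be the union of the rectangles from $\cA$.

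\begin{lem}\label{region}
\begin{enumerate}[(i)]
\item An inversion of $\la'$ whose rectangle lies in $\cU$ belongs to $\cA$.
\item The set $\cU$ does not contain $(i_0,0)$. It contains no cell $(p,v)$ with $p\in\{i_0-1,i_0,j_0-1,j_0\}$ and $v$ within distance $3$ of $\pm a$.
\end{enumerate}
\end{lem}
\begin{proof}
A rectangle for an arrow into a relay stays within the positions of one column group. A rectangle for an arrow out of a relay stays within the values of one level group. So $\cU$ contains no cell where $p$ separates two column groups and $v$ separates two level groups. This applies to $(i_0,0)$. It also shows that an inversion as in (i) lies within one column group or one level group.

Suppose that a rectangle from $\cA$ contains $(p,v)$, where $p$ and $p+1$ are positions of a vertex $u$ and $v$ is within distance $3$ of the value of $u$. We claim that the rectangle ends in $u$. For an arrow into a relay, the earlier relays of the column group have values far below the rectangle. For an arrow out of a relay, the lower relays of the level group lie to the left of the rectangle. This proves the claim. It follows that $v>\la'_p$ and that $p+1$ is not the last position of $u$.

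The rectangle of $(i,j)$ contains $(i,\la'_i-\frac12)$ and $(j-1,\la'_j+\frac12)$. If it lies in $\cU$, then $i$ is therefore a last position, and $j$ is not the last position of a vertex of size at least $2$. The inversions within a group with these properties are exactly those in $\cA$. This proves (i).

The column groups of $o^+$ and $o$ contain no relays. The rectangles in the level group of $o^+$ have $p\le i_0-2$. Those in the level group of $o$ start in the column group of $o'$, so they have $i_0<p\le j_0-2$. This proves (ii).
\end{proof}

\begin{lem}\label{smooth}
One can compute in polynomial time a weight $\eta\preceq\la'$ such that $r_\eta=r_{\la'}$ exactly outside $\cU$, and $[M^0_{\la'}:L^0_\eta]=1$.
\end{lem}
\begin{proof}
Consider the variety of flags $(V^{>v})_{v\in\Z}$ in $\C^n$ with $\dim V^{>v}=r_{\la'}(n,v)$. Let $\C^p$ be spanned by the first $p$ basis vectors. The Schubert variety $X_\mu$ is given by $\dim(\C^p\cap V^{>v})\ge r_\mu(p,v)$. By the Kazhdan--Lusztig theorem, $[M^0_{\la'}:L^0_\mu]=1$ if $X_\mu$ is smooth along the cell of $\la'$.

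A transversal slice to that cell has coordinates $t_{ij}$ indexed by the inversions of $\la'$. The space $V^{>v}$ is spanned by the vectors $\mathbf e_i+\sum_jt_{ij}\mathbf e_j$ with $\la'_i>v$. Let $Y$ be the coordinate subspace for $\cA$. No position is both a first and a second member in $\cA$, so on $Y$ we have
$$\dim(\C^p\cap V^{>v})=r_{\la'}(p,v)-\operatorname{rank}\,(t_{ij})_{i\le p<j,\ \la'_i>v>\la'_j}.$$
Let $\eta$ label the cell of a generic point of $Y$. The generic ranks are sizes of maximum matchings, so $\eta$ is computable in polynomial time. They vanish exactly outside $\cU$.

At a cell $(p,v)\notin\cU$, the linear part of the Schubert condition for $X_\eta$ says that $t_{ij}=0$ whenever the rectangle of $(i,j)$ contains $(p,v)$. By Lemma~\ref{region}(i), the tangent space at the origin to the slice of $X_\eta$ lies in $Y$. That slice contains $Y$, so it is smooth at the origin.
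\end{proof}

For an inversion $(i,j)$ of $\la'$, it follows that $[M^0_{s_{ij}\la'}:L^0_\eta]$ is $1$ if $(i,j)\in\cA$ and $0$ otherwise. Here we use that $M^0_{s_{ij}\la'}$ embeds in $M^0_{\la'}$.

By Lemma~\ref{region}(ii), $\eta$ has the entry $a$ in position $i_0$ and the entry $-a-1$ in position $j_0$. Its entries $a+2$ lie before $i_0$, and its entries $-a+1$ lie between $i_0$ and $j_0$. Let $l_0$ be the last position of $-a+1$ in $\eta$.

For a weight $\mu$, let $\mu^\flat$ be obtained by rounding each entry within distance $2$ of $\pm a$ to $\pm a$. We set
$$\zeta=\eta^\flat-\alpha_{i_0l_0}.$$
Since $\eta^\flat\preceq\la$, Lemma~\ref{link} shows that $L_\zeta$ is a constituent of $M_\la$.

\subsection{The function $\Phi$}
Let $\la^+$ be the decreasing rearrangement of $\la'$. Project a module to the central character of $\la'$ and restrict it to $\mf{gl}(n)$. Then project to the central character of $M^0_{\la^++\rho}$ and translate to that of $M^0_{\la^+}$.

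This exact functor kills $M_\mu$ unless $\mu\in W\la'$, since $\la'$ is typical. In the latter case, the only exponents of \eqref{chi} that survive are the $w(\la^++\rho)$ with $w\la^+=\mu$, by comparing lengths. So $M_\mu$ goes to a fixed positive multiple of $M^0_\mu$. We obtain a function $\Phi_0$, non-negative on simple modules, with $\Phi_0(M_\mu)=[M^0_\mu:L^0_\eta]$ for all $\mu$. Define
$$\Phi=\Phi_0\circ\mathsf F_{a-1}^{(m-1)}\circ\mathsf E_a\circ\mathsf F_{a+1}^{(m-1)}\circ\mathsf F_a^{(m-1)}.$$
Then $\Phi(M_\mu)$ is a sum over the four-step \emph{paths} from $\mu$ to weights $\mu'\succeq\eta$. It is zero for all but finitely many $\mu$.

\begin{lem}\label{Phi}
We have $\Phi(M_\la)=\Phi(L_\zeta)=1$, and the element of Theorem~\ref{rank} is
$$\Delta=\prod_{(i,j)\in\cA}(y_i-y_j)\prod_{j_0-m<l<j_0}(y_{i_0}+y_l).$$
\end{lem}
\begin{proof}
\emph{Even factors.} A path from $\la$ chooses one entry of $o^+$ to stay at $a$, and one entry of $o$ to drop to $-a-1$. Choosing $i_0$ and $j_0$ gives $\la'$. Any other choice gives a weight below $\la'$ whose rank function is smaller at $(i_0-1,a+\frac12)$ or $(j_0-1,-a-\frac12)$. These cells are outside $\cU$, so such a weight contributes nothing. Hence $\Phi(M_\la)=1$.

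For an inversion $(i,j)$ of $\la$, the paths from $s_{ij}\la$ end in the same weights with the entries $i$ and $j$ exchanged, and these are lower still. So $\Phi(M_{s_{ij}\la})=[M^0_{s_{ij}\la'}:L^0_\eta]$, as required.

\emph{Odd factors.} Let $i$ and $l$ be positions of $o^+$ and $o$. A path from $\la-\alpha_{il}$ ends with $a$ in position $i$, and with $-a-1$ in a freely chosen position of $o$ other than $l$. Hence $\Phi(M_{\la-\alpha_{il}})$ is $1$ if $i=i_0$ and $l\ne j_0$, and $0$ otherwise.

Now let $r\ge2$. If $r<a$, no path from $\la-r\alpha_{il}$ moves the entries $\pm(a-r)$, so it ends in an atypical weight. If $r>a$, it ends in a weight whose rank function at $(i_0,0)$ is smaller than that of $\eta$. In both cases $\Phi(M_{\la-r\alpha_{il}})=0$.

\emph{The value on $L_\zeta$.} It suffices to show that the only path from a weight $\mu\le\zeta$ to a weight $\mu'\succeq\eta$ is a single path from $\zeta$ to $\eta$.

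We have $\mu^\flat=\mu'^\flat\succeq\eta^\flat=\zeta^\flat$. If this inequality were strict, some partial sum of $\mu^\flat$ would exceed that of $\zeta^\flat$ by at least $20n$, contradicting $\mu\le\zeta$. So $\mu'$ differs from $\eta$ only by permuting the entries near $a$, and those near $-a$. Both sets of entries are weakly decreasing in $\eta$, hence $\mu'=\eta$.

Consider the sum of the first $i_0$ entries. Each of the first two steps raises it by at most $m-1$, and the third does not raise it. The fourth raises it by at most $1$, since $\eta$ has only one entry $a$. This sum is $2m-1$ larger for $\eta$ than for $\zeta$, so $\mu\le\zeta$ forces equality at each step.

The path is then determined by the choice of the one entry $-a+1$ of $\eta$ which was not raised in the last step. Choosing position $l_0$ gives $\mu=\zeta$, and any other choice gives $\mu>\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{net}]
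The stabiliser of $\la$ is the product of the groups $S_{m_u}$ over all vertices of the subdivided network. Let $s$ generate the factor for $q$, and let $W'$ be the product of the other factors. We apply Theorem~\ref{rank} to $W'\times\langle s\rangle$ and to $W'$.

Let $c_u$ be the variable $y_i$ at the last position of $u$. The coinvariant algebra of $S_{m_u}$ is free of rank $(m_u-1)!$ over $\C[c_u]/(c_u^{m_u})$. In it, the product of the $X\mp y_j$ over the other positions of $u$ equals $h_{m_u}(X,\pm c_u)$. By Lemma~\ref{Phi}, $\Delta$ thus becomes the element associated with the subdivided network.

Lemma~\ref{elim}, with $\ell=1$ and $\kappa=0$, identifies the variable of each relay with that of the head of its arrow. This gives the first formula, with $C=\prod_u(m_u-1)!$. Passing to $W'$ sets $c_q=0$ and does not change $C$.
\end{proof}

\section{The complexity of the primitive spectrum}\label{SecMain}

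\begin{thm}\label{main}
\begin{enumerate}[(i)]
\item The problem $\INC$ lies in $\PS$.
\item Every language in $\PS$ is accepted by a nondeterministic polynomial time machine which makes two queries to $\INC$, and accepts only if both inclusions hold.
\end{enumerate}
In particular, $\mathrm{NP}^{\INC}=\PS$.
\end{thm}

Before giving the proof, we spell out the consequence for Kazhdan--Lusztig theory.

\begin{cor}
Unless $\mathrm{CH}=\PS$, the problem $\INC$ cannot be decided in polynomial time, nor in the counting hierarchy, with an oracle for a function in $\mathrm{GapP}$. This includes the coefficients of the Kazhdan--Lusztig polynomials of all classical Weyl groups. By contrast, the inclusion problem for integral weights of $\mf{gl}(n)$ lies in $\mathrm{NP}^{\mathrm{PP}}\subseteq\mathrm{CH}$.
\end{cor}
\begin{proof}
Such an algorithm would put $\INC$, and hence $\PS$, in $\mathrm{CH}$. Unfolding the defining recursion writes a Kazhdan--Lusztig coefficient as a signed sum, over Bruhat chains, of products of coefficients of $R$-polynomials, see \cite{Br}. The latter are signed counts of subwords \cite{De}. So these coefficients are in GapP. For $\mf{gl}(n)$, the criterion \eqref{incl} holds as well, and $[wL_\la:L_\mu]$ is a signed sum of products of two Kazhdan--Lusztig polynomials evaluated at $1$.
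\end{proof}

\subsection{Simulating a circuit}
Let $Q=\C[x_1,\dots,x_k]/(x_1^2,\dots,x_k^2)$, and write $x_S=\prod_{i\in S}x_i$.

\begin{prop}\label{circuit}
Given a Boolean circuit which recognises a family $\cS$ of $d$-element subsets of $\{1,\dots,k\}$, one can construct in polynomial time a network $\Gamma$ with a vertex $q$ of size $2$ such that
$$\dim\Delta_\Gamma T=\dim fQ,\qquad\dim\Delta_\Gamma(T/c_qT)=\dim f(Q/x_1Q),$$
for some $f=\sum_{S\in\cS}\kappa_Sx_S$ in which all coefficients $\kappa_S$ are non-zero.
\end{prop}
\begin{proof}
Introduce a variable with values $\pm1$ for each input and each gate, and another for its negation. Call these $z_1,\dots,z_r$, with the inputs first and with $+1$ meaning true. The correctness of the computation and its acceptance can be expressed by constraints of the two forms
$$\sum_{i\in I}z_i+|I|\ne0\qquad\text{and}\qquad z_i+z_j-2\ne0.$$
The first is a disjunction, and the second forbids that two variables are both true. The solutions are in bijection with $\cS$.

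We introduce a variable $\tau$ to make the constraints homogeneous. Each constraint then says that the sum of a \emph{list} of elements $z_i$, $\tau$ and $-\tau$ is non-zero. We repeat each constraint $k+1$ times, and let $g$ be the resulting number of constraints. Let $\ell_c$ be the length of the list of a constraint $c$. Put
$$\delta=r+\sum_c(\ell_c-1)+d,\qquad m=2k+g-r-d+1.$$
Since $g\ge(k+1)r$, we have $m\ge2$.

The vertices of $\Gamma$ are, in this order, the constraints, $z_1,\dots,z_r$, $o^+$, $o'$, $o$ and $x_1,\dots,x_k$. We take $q=x_1$. The $x_i$ have size $2$, the three distinguished vertices have size $m$, and the $z_i$ have size $2m$. There are arrows $z_i\to o^+$ and $z_i\to o'$ for all $i$, arrows $z_i\to x_i$ and $o'\to x_i$ for $i\le k$, and an arrow $o'\to o$.

A constraint $c$ has one arrow for each element of its list, going to $z_i$, $o'$ or $o^+$ for the elements $z_i$, $\tau$ or $-\tau$ respectively. Its size is the sum of the sizes of the heads of these arrows, minus $\ell_c$.

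We denote the variable of a vertex by the name of the vertex, and set $\tau=c_o$. We apply Lemma~\ref{elim} to the vertices before $o$, in order, taking $\kappa=\ell_c$ for constraints and $\kappa=0$ otherwise. The factors for arrows into the $x_i$ are left untouched. The result is $\Delta_\Gamma T\cong E\,(B/\tau^mB)$, where
$$B=Q[\tau,z_i,c]\Big/\Big(z_i^2-\tau^2,\ \prod_{b\in\operatorname{list}(c)}(c-b)\Big),\qquad E=\prod_{i\le k}(z_i+x_i)(\tau+x_i)\prod_cc^{\ell_c}.$$
The same holds modulo $x_1$.

The graded algebra $B$ is free over $\C[\tau]$, with basis the monomials $x_Sz_I\prod c^{j_c}$ for $j_c<\ell_c$. We claim that $E$ involves only basis elements of degree at most $\delta$, and that its part in those of degree $\delta$ is
\begin{equation}\label{top}
\tau^{m-1}f\,z_1\cdots z_r\prod_cc^{\ell_c-1},
\end{equation}
with $f$ as in the statement. The power of $\tau$ is dictated by $\deg E=\delta+m-1$, so we may set $\tau=1$. Then
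$$E=\sum_{\epsilon\in\{\pm1\}^r}E(\epsilon)\prod_{i=1}^r\frac{1+\epsilon_iz_i}2,$$
where $E(\epsilon)$ is obtained by substituting $z=\epsilon$.

The factor $(\epsilon_i+x_i)(1+x_i)$ is $1+2x_i$ if $\epsilon_i=1$, and $-1$ otherwise. The factor $c^{\ell_c}$ reduces to a polynomial of degree less than $\ell_c$, in which the coefficient of $c^{\ell_c-1}$ is the sum of the list.

If $\epsilon$ is the solution belonging to $S\in\cS$, the top term of $E(\epsilon)$ is therefore a non-zero multiple of $x_S\prod c^{\ell_c-1}$. If $\epsilon$ is not a solution, it violates at least $k+1$ constraints. Then $E(\epsilon)$ has degree at most $\sum(\ell_c-1)-(k+1)+k$, which is too small to contribute. This proves the claim.

Thus $E$ equals \eqref{top} in $B/\tau^mB$. There, the element \eqref{top} is killed by $\tau$, by the $z_i$ and by the $c$. It generates a copy of $fQ$, and modulo $x_1$ a copy of $f(Q/x_1Q)$.
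\end{proof}

\subsection{Simulating polynomial space}
For $f\in Q$, set $\beta(f)=\dim fQ-2\dim f(Q/x_1Q)$.

\begin{lem}\label{machine}
Fix a language in $\PS$. From an input word, one can construct in polynomial time a circuit as in Proposition~\ref{circuit} such that, for every choice of non-zero coefficients $\kappa_S$, we have $\beta(f)>0$ if and only if the word lies in the language.
\end{lem}
\begin{proof}
Take a deterministic polynomial space machine, with a step counter, for the complement of the language. We encode its configurations as strings $v\in\{0,1\}^e$, with $e\ge4$. Each string is accepting, is rejecting, or has a successor $v^+$ computable in polynomial time. Because of the counter there are no cycles. Let $p$ be the initial configuration.

Take variables $X_{i,0},X_{i,1},Y_i$ for $i\le e$, and set $X_v=\prod_iX_{i,v_i}$, $Y=\prod_iY_i$ and $P=X_pY$. Let $\mathcal G$ be the following family of polynomials of degree $e$:
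\begin{enumerate}[(a)]
\item $X_v+X_{v^+}$, for each $v$ which has a successor;
\item $X_v$, for each accepting $v$;
\item each monomial of degree $e$ dividing $P$, except $X_p$ and $Y$.
\end{enumerate}
Members of $\mathcal G$ can be labelled by $2e+1\le3(e-1)$ bits. Using $e-1$ groups of eight new variables, we can therefore attach to them distinct squarefree monomials $Z_G$ of degree $e-1$, in a way that is decodable in polynomial time. With one more variable $U$, we put
$$V_0=\sum_{G\in\mathcal G}Z_G\,G,\qquad V=UV_0+P.$$
The polynomial $V$ is multilinear and homogeneous of degree $2e$.

Number its $k$ variables with $U$ first. Let $\cS$ consist of the complements of the supports of the monomials of $V$. This family is recognisable in polynomial time. Let $x_i$ act as the derivative with respect to the $i$th variable. Then $f$ sends the product of all variables to $V$, with its coefficients replaced by other non-zero numbers. We keep the notation $V,V_0,\mathcal G$ for the modified polynomials.

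Let $\mathcal D$ be the space of all derivatives of $V_0$. Let $\mathcal I$ be the annihilator of $V_0$ among the operators not involving $x_1$, so that $\mathcal D=\mathcal I^\perp$. Then $\dim f(Q/x_1Q)=\dim\mathcal D$, and $\dim fQ$ is the dimension of the space of derivatives of $V$. Taking the coefficient of $U$ maps the latter space onto $\mathcal D$, with kernel $\mathcal D+\mathcal IP$. So $\beta(f)>0$ if and only if $\mathcal IP\not\subset\mathcal D$. This happens if and only if the form
$$(D,D')\;\longmapsto\;\sum_{P=P'P''}\langle D,P'\rangle\langle D',P''\rangle$$
is non-zero on $\mathcal I$. The sum is over factorisations into monomials, and $\langle D,P'\rangle$ is the constant term of $DP'$.

The part of $\mathcal D$ of degree $e$ which is free of the variables in the $Z_G$ is the span of $\mathcal G$. So $\mathcal D$ contains all divisors of $P$ of degree at most $e$, with the possible exceptions of $X_p$ and $Y$. Only the two factorisations into $X_p$ and $Y$ can therefore contribute to the form.

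We have $Y\notin\mathcal D$. The configuration graph is a forest whose roots are the halting configurations. So, whatever the non-zero coefficients, $X_p\in\mathcal D$ if and only if the root of $p$ is accepting. In that case the form vanishes. Otherwise some $D\in\mathcal I$ pairs non-trivially with both $X_p$ and $Y$, and the form is non-zero on $(D,D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) By \eqref{incl}, it suffices to compute $[wL_\la:L_\mu]$ for each $w$ in polynomial space. The constituents $L_\nu$ of $wL_\la$ satisfy $|\nu|\le|\la|+n$. For such $\nu$, the exponents of $\chi(L_\nu)$ have polynomial size, and its coefficients are alternating sums of weight multiplicities at polynomial depth.

Up to a known power of $2$, such a multiplicity is the rank of a Shapovalov matrix for the module induced from the whole Clifford algebra. This matrix has exponential size and rational entries, which can be computed in polynomial space by commuting generators. We then solve a triangular system of exponential size, to expand $w\chi(L_\la)$ in the $\chi(L_\nu)$. Ranks and inverses can be computed in space polylogarithmic in the size of the matrix \cite{Bo,BGH}. This proves (i).

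(ii) Apply Lemma~\ref{machine}, Proposition~\ref{circuit} and Theorem~\ref{net} to an input word. In polynomial time, we obtain $\la,\zeta,W'$ and $s$ such that the word lies in the language if and only if
$$C\beta(f)=[\Sigma_{W'}(s-1)L_\la:L_\zeta]=\sum_\nu[(s-1)L_\la:L_\nu]\,[\Sigma_{W'}L_\nu:L_\zeta]$$
is positive. Both factors in each term are non-negative: the first by Lemma~\ref{Wact}, the second because the functor $\theta$ from the proof of Theorem~\ref{rank} realises $\Sigma_{W'}$.

The first factor is positive if and only if $\nu\ne\la$ and $\la\tle_{\langle s\rangle}\nu$.

The second factor is zero if $L_\nu$ is $s'$-finite for a simple reflection $s'\in W'$. Otherwise $[-:L_\nu]$ is $W'$-invariant, so $L_\nu$ occurs in the effective $W'$-invariant class $\Sigma_{W'}L_\nu$. The constituents of that class are then exactly the $L_\mu$ with $\nu\tle_{W'}\mu$.

The machine therefore guesses a weight $\nu\ne\la$, with $|\nu|\le|\la|+n$, which is weakly increasing on each block of $W'$. It accepts if
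$$\la\tle_{\langle s\rangle}\nu\qquad\text{and}\qquad\nu\tle_{W'}\zeta .$$
By Theorem~\ref{rigid}, each of these two conditions is one query to $\INC$.
\end{proof}

\end{document}
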